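\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\E}{\mathbf E}
\newcommand{\er}{\mathfrak e}
\newcommand{\s}{\mathfrak s}
\newcommand{\loc}{{\rm loc}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{On the local eigenvalue statistics of a random subgraph of the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Keep every edge of the $n$-cube independently with a fixed probability $p\in(1/2,1)$. We prove that near every nonzero energy the eigenvalues of the normalized adjacency matrix, viewed on the scale $2^{-n}$ of their spacing, converge to the sine process of the Gaussian Orthogonal Ensemble. We also prove that the corresponding eigenvectors are completely delocalized.
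\end{abstract}

\section{Introduction and Formulation of Results}

The vertices of the $n$-cube $Q^n$ are the $N=2^n$ binary words of length $n$, and two words are adjacent when they differ in one letter. Keeping each edge independently with probability $p$ gives the random subgraph $Q^n_p$. Its connectivity threshold is $p=1/2$ \cite{Bu,ES}. Soshnikov \cite{So} found its largest eigenvalue for $p\le n^{-1+o(1)}$, and Soshnikov and Sudakov \cite{SS} did so for all $p$. At the end of \cite{So} it is asked what the local statistics of the eigenvalues are, in particular at the edge, and whether they are universal. We answer this question in the bulk of the spectrum, for every fixed $p$ above the connectivity threshold.

Bulk universality is known for Wigner matrices \cite{ESY,TV}, for Erd\H os--R\'enyi graphs of growing degree \cite{EKYY,HLY,HK,ER} and for random regular graphs \cite{HHW,O1}. In those models the vertices are exchangeable. Delocalization and universality in a fixed geometry have been obtained for band matrices of polynomial width \cite{YY} and for lattice models at weak disorder \cite{O2,An}. The cube has a fixed geometry and degree only $\log_2N$. Its disorder is discrete and is not weak, and the mean of its adjacency matrix is as important as the fluctuation.

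Let $H$ and $Q$ be the adjacency matrices of $Q^n_p$ and $Q^n$, both divided by $\sqrt n$. Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $H$, and put $\sigma^2=p(1-p)$. For real $E$ the equation
\[
m=\frac1{\sqrt{2\pi}}\int\frac{e^{-x^2/2}\,dx}{px-E-\sigma^2m}
\]
has a unique solution $m=m(E)$ with $\Im m>0$, and it is continuous in $E$ \cite{Bi}. The function $\varrho=\pi^{-1}\Im m$ is the density of the free convolution of a Gaussian law and a semicircle law.

\begin{remark}
Since the cube is bipartite, the spectrum is symmetric about $0$. The energy $E=0$ must therefore be excluded from any statement about the sine process.
\end{remark}

\begin{theorem}
Let $p\in(1/2,1)$ be fixed.

(i) For every $E\ne0$ the point process $\sum_j\delta_{\pi\varrho(E)N(\lambda_j-E)}$ converges in distribution, in the vague topology, to the $\mathrm{Sine}_1$ process of intensity $1/\pi$, that is, to the bulk limit of the Gaussian Orthogonal Ensemble.

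(ii) Let $I\subset\mathbb R\setminus\{0\}$ be compact. With probability $1-O(e^{-cn})$, every unit eigenvector $u$ of $H$ with eigenvalue in $I$ satisfies $\|u\|_\infty^2\le(\log N)^C/N$.
\end{theorem}

\begin{remark}
We identify the limit by the following criterion of Bourgade and Huang \cite[Theorem 1.9]{BH}. Let $\s(w)=c_N+\sum_{j\le N}(x_j-w)^{-1}$, with real $c_N$ and random real $x_j$, and let $\Omega$ be events of probability tending to one. Suppose that for each $q\ge1$, locally uniformly in $w_1,\dots,w_q\notin\mathbb R$,
\begin{equation}\label{loop}
\E\,1_\Omega\Big[\big(\s'(w_1)+\s(w_1)^2+1\big)\prod_{j\ge2}\s(w_j)+2\sum_{j\ge2}\partial_{w_j}\frac{\s(w_1)-\s(w_j)}{w_1-w_j}\prod_{i\ne1,j}\s(w_i)\Big]\to0 .
\end{equation}
Then $\sum\delta_{x_j}$ converges to $\mathrm{Sine}_1$.
\end{remark}

\begin{remark}
The proof has three parts. Lemmas 1--5 show that the Green function at every vertex forgets what lies outside a ball of radius $\log^Cn$. They use the sphere-by-sphere recursion in the Siegel half-space, in the manner of Froese, Hasler and Spitzer \cite{FHS}. Lemmas 6--8 descend from there almost to the scale $1/N$. We put absorbing potentials on a sparse set of edges and trade them gradually for resampling of those edges. The potentials are those of the coherent potential approximation \cite{Sov}. Trading noise for a complex potential is the method of stochastic characteristics \cite{vSW,YY}, of which \cite{HK} is a Bernoulli version. Viewing $|G_{xy}|^2$ as a network of conductances goes back to \cite{But}; see also \cite{QD}. Finally, Lemma 9 returns to the true Green function and leads to \eqref{loop}.
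\end{remark}

The letters $c,C$ denote positive constants, uniform for $E$ in a compact subset of $\mathbb R\setminus\{0\}$. We write $\|\cdot\|$, $\|\cdot\|_\HS$, $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms. Section 2 contains the proof of the Theorem, Section 3 four auxiliary lemmas, and Section 4 some open problems.

\section{Proof of Theorem}

Let $\xi_a$ be the indicator of the edge $a$, and put $W=H-pQ$, $\zeta=E+\sigma^2m$ and $d_w=\deg(w)/n$. Let $\Omega=\{\min_wd_w\ge c_0\}$. Since $2(1-p)<1$, we have $\Pr(\Omega^c)\le e^{-cn}$ for all small $c_0>0$, and everything below holds for any such $c_0$. A statement holds \emph{with overwhelming probability} (w.o.p.) if the probability that it fails and $\Omega$ holds is $O(N^{-D})$ for every $D$. Put
\[
\tau=\exp(-\log^{10}n),\qquad s_0=\lceil\log^7n\rceil ,
\]
and let $J$ be a multiple of $4$ between $\log^{100}n$ and $\log^{101}n$. A quantity is \emph{negligible} if it is $O(\tau^c)$. The symbol $\er$ stands for a number, vector or matrix of norm $O(n^{-1/5}\log^Cn)$. Call $w$ \emph{atypical} if $|d_w-p|>n^{-1/5}$.

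\begin{lemma}
For any fixed $\delta>0$ the following hold w.o.p.

(a) $\|W\|\le\log n$.

(b) For a vertex $u$, let $\xi_{ij}$ be the indicator of $\{u+e_i,u+e_i+e_j\}$. For every $u$, the matrices with zero diagonal and entries $\xi_{ij}-p$ and $\xi_{ij}\xi_{ji}-p^2$ have norm at most $n^{3/4}$.

(c) Every ball of radius $\log^{102}n$ contains at most $\sqrt n$ atypical vertices, and at most $\log n$ vertices with $|d_w-p|>\delta$.

(d) The ends of every edge of $Q^n$ are joined by a path of length five in $Q^n_p$.
\end{lemma}

\begin{proof}
Part (a) follows from \cite[Corollary 3.12, Remark 3.13]{BvH}. Part (b) is the standard norm bound for Wigner and i.i.d.\ matrices, which fails with probability $e^{-cn^{3/2}}$. Part (c) follows from Hoeffding's inequality and a union bound, because degrees in one parity class are independent. For (d), condition on the edges at two adjacent vertices $x,y$. On $\Omega$ there are $cn^2$ paths $x$, $x+e_i$, $x+e_i+e_j$, $y+e_i+e_j$, $y+e_j$, $y$ whose first and last edges are present and whose middle triples of edges are disjoint.
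\end{proof}

Let $\cG$ be the event that $\Omega$ and (a)--(d) hold, with $\delta$ small.

Fix a vertex $x$ and let $L_r$ be the sphere of radius $r$ about it. Let $B_r$ and $\bar B_r$ be the $L_r\times L_{r+1}$ blocks of $H$ and $Q$, and put $B_r^\circ=B_r-p\bar B_r$. All three have norm at most $\sqrt{r+1}$. We call the edges in $B_r$ \emph{layer} $r$. By the usual $\mathfrak{sl}_2$ decomposition, $\ell^2(L_r)$ is an orthogonal sum of \emph{sectors} $j=0,\dots,r$. Sector $0$ is $\ker\bar B_{r-1}$, the map $\bar B_r^T$ takes sector $j$ onto sector $j+1$, and $\bar B_r\bar B_r^T=(j+1)(1-(2r-j)/n)$ on sector $j$.

Let $\gamma_0=m,\gamma_1,\dots$ be the numbers of Lemma 10, and let $\bar\Gamma_r$ act as $\gamma_j$ on sector $j$. Put
\[
h(d)=d(1-d)m+d^2\gamma_1,\qquad m_d=-\frac1{E+h(d)},\qquad\tilde\Gamma_r=\bar\Gamma_r+\diag(m_{d_w}-m)_{w\in L_r}.
\]
Then $m_p=m$, and $\Im h(d)\ge c$ for $c_0\le d\le1$. For $z=E+i\eta$ with $\tau^2\le\eta\le n^{-2}$ consider the recursion
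\begin{equation}\label{rec}
\Gamma_r=-(z+B_r\Gamma_{r+1}B_r^T)^{-1}.
\end{equation}
Let $\Gamma^\loc_r$ be its solution with $\Gamma^\loc_J=\bar\Gamma_J$.

The recursion acts on complex symmetric matrices with positive definite imaginary part. For two such matrices put $\hat\Gamma=(\Im\Gamma)^{-1/2}(\Gamma'-\Re\Gamma)(\Im\Gamma)^{-1/2}$ and $Y=(\hat\Gamma-i)(\hat\Gamma+i)^{-1}$. The \emph{Cayley coordinate} $Y$ of $\Gamma'$ ranges over the open unit ball, and $\operatorname{dist}(\Gamma,\Gamma')=\operatorname{artanh}\|Y\|$ is the Carath\'eodory metric. Rays from the origin are geodesics. Holomorphic maps, such as \eqref{rec}, do not increase this metric \cite{Ha}.

\begin{lemma}
On $\cG$, for $r<J$, we have $\|\tilde\Gamma_r\|\le C$ and $\Im\tilde\Gamma_r\ge c/(r+1)$. If $\Gamma=\bar\Gamma_{r+1}$ or $\Gamma=\tilde\Gamma_{r+1}+\er$, then
\begin{equation}\label{one}
z+B_r\Gamma B_r^T=\zeta+p^2\bar B_r\Gamma\bar B_r^T+\diag\big(h(d_w)-h(p)\big)+\er=-\tilde\Gamma_r^{-1}+\er .
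\end{equation}
Moreover $\Gamma^\loc_r=\tilde\Gamma_r+\er$.
\end{lemma}

\begin{proof}
Drop the index of $B$ and let $\Delta=\diag(d_w-p)$. Two vertices of $L_r$ with a common neighbour in $L_{r+1}$ have a unique common neighbour $u\in L_{r-1}$. So the off-diagonal parts of $BB^T-p^2\bar B\bar B^T$ and $B\bar B^T-p\bar B\bar B^T$ are sums over $u$ of submatrices of the matrices in Lemma 1(b), divided by $n$. Each vertex occurs in $r$ of the summands. Hence
\[
BB^T=\sigma^2+p^2\bar B\bar B^T+\Delta+\er,\qquad B\bar B^T=p\bar B\bar B^T+\Delta+\er .
\]
Let $P$ project on the atypical vertices, so that $\Delta=\Delta P+\er$. The columns of $B_t$ and $\bar B_t$ have norm at most $\sqrt{(t+1)/n}$, so $B_tP$ and $\bar B_tP$ are $\er$ for all $t<J$. This has two consequences. We may assume $\Gamma=\bar\Gamma_{r+1}$. Also, a matrix of norm at most $J^C$ that is scalar on each sector acts on the range of $P$ as on sector $0$, up to $\er$.

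Write $\bar\Gamma_{r+1}=m+\bar B^T\chi\bar B$, where $\chi$ is bounded, scalar on each sector, and equal to $\gamma_1-m+\er$ on sector $0$. Then
\[
B\bar\Gamma_{r+1}B^T=\sigma^2m+p^2\bar B\bar\Gamma_{r+1}\bar B^T+m\Delta+(\gamma_1-m)(2p\Delta+\Delta^2)+\er ,
\]
which is the first equality in \eqref{one}. By \eqref{gam}, $\zeta+p^2\bar B\bar\Gamma_{r+1}\bar B^T=-\bar\Gamma_r^{-1}+\er$. All these matrices commute with $P$ up to $\er$. Looking at the ranges of $P$ and $1-P$ separately and using Lemma 10(a) gives the second equality and the bounds on $\tilde\Gamma_r$.

Thus one step of \eqref{rec} takes $\bar\Gamma_{r+1}$ or $\tilde\Gamma_{r+1}$ to within distance $\er$ of $\tilde\Gamma_r$. Later steps do not increase these errors, and there are at most $J$ of them.
\end{proof}

The derivative of \eqref{rec} from level $s$ to level $r$, along $\Gamma^\loc$, is $Y\mapsto F^TYF$ with $F=B_{s-1}^T\Gamma^\loc_{s-1}\cdots B_r^T\Gamma^\loc_r$.

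\begin{lemma}
Let $s\le J$ and $r=s-\lceil J^{3/5}\rceil\ge0$. Let $Y$ be independent of the layers below $s$. For every $D$, we have $\|F^TYF\|\le J^{-D}\|Y\|$ with probability $1-O(e^{-n^c})$.
\end{lemma}

\begin{proof}
Outside an event of probability $e^{-n^c}$, Lemma 2 applies and there is no atypical vertex below level $J$. By \eqref{one}, $B_t^T\bar\Gamma_t$ then has norm $1+\er$ between the norms defined by $\Im\bar\Gamma_t$ and $\Im\bar\Gamma_{t+1}$. So products of consecutive such factors have norm at most $J^C$, and replacing $\Gamma^\loc$ by $\bar\Gamma$ changes $F$ by $\er$. Put
\[
\Psi_t=\bar\Gamma_tB_{t-1}^T\bar\Gamma_{t-1}\cdots B_r^T\bar\Gamma_r,\qquad M_{t',t}=\bar\Gamma_t\,p\bar B_{t-1}^T\bar\Gamma_{t-1}\cdots p\bar B_{t'}^T\bar\Gamma_{t'},
\]
and $\cE_t(Y)=\Psi_t^TY\Psi_t$. Since $\|\bar\Gamma_s^{-1}\|\le J^C$, it suffices to bound $\cE_s(Y)$ for deterministic $Y$ with $\|Y\|\le1$. By Lemma 10(b), $\|M_{t',t}\|\le J^Ce^{-c(t-t')/\sqrt J}$.

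For $y\in L_{t'}$ let $\chi_j$ be the normalized indicator of the descendants of $y$ in $L_{t'+j}$. Direct counting gives $\bar B^T\chi_j=\sqrt{j+1}\chi_{j+1}+\er$ and $\bar B\chi_j=\sqrt j\chi_{j-1}+\er$. So $\chi_j$ lies in sector $j$ up to $\er$, and, with $a_j$ as in Lemma 10,
\begin{equation}\label{coh}
M_{t',t}e_y=a_{t-t'}\chi_{t-t'}+\er .
\end{equation}

Expanding according to the last factor $B^\circ$,
\[
\Psi_t=M_{r,t}+\sum_{r\le t'<t}M_{t'+1,t}(B^\circ_{t'})^T\Psi_{t'} .
\]
Insert this on both sides of $\cE_t(Y)$. A term with two indices $t'>t''$ contains $B_{t'}^\circ Z$, where $Z=M^T_{t'+1,t}YM_{t''+1,t}(B^\circ_{t''})^T$. The rows of $Z$ have norm at most $n^{-1/3}$ by Lemma 11(a), so the term is $\er$ by Lemma 11(b). The case $t'<t''$ is the transpose, and Lemma 11(c) handles $t'=t''$. Therefore, for any bounded deterministic $Y$ on $L_t$,
\begin{equation}\label{ren}
\cE_t(Y)=\sum_{r\le t'<t}\cE_{t'}(Y_{t'})+O(J^C\|M_{r,t}\|\,\|Y\|)+\er ,
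\end{equation}
with deterministic diagonal matrices $Y_{t'}$. By \eqref{coh}, $\|Y_{t'}\|\le|\omega_{t-t'}|\|Y\|+\er$, where $\omega_j=\sigma^2a_{j-1}^2$. If $Y$ is itself diagonal, then $Y_{t'}=\omega_{t-t'}\operatorname{Av}Y+\er$. Here $\operatorname{Av}$ averages over descendants, and a composition of such averages is again one.

Apply \eqref{ren} at level $s$. With $u_j$ from Lemma 10(c), put $D_t=\sum_{t\le t'<s}u_{t'-t}\operatorname{Av}Y_{t'}$. Then $Y_t=D_t-\sum_{t<t'<s}\omega_{t'-t}\operatorname{Av}D_{t'}$. Applying \eqref{ren} to each $D_t$ and summing gives
\[
\|\cE_s(Y)\|\le J^C\Big(\|M_{r,s}\|+\sum_{r\le t<s}\|M_{r,t}\|\,\|D_t\|\Big)+\er .
\]
By Lemma 10, $\|D_t\|=O((s-t)^{-D})+\er$ for every $D$. One of $s-t$ and $t-r$ is at least $J^{3/5}/2$, so every term is smaller than any power of $1/J$.
\end{proof}

The probability in Lemma 3 is too weak for a union bound over the cube. The next estimate repairs this.

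\begin{lemma}
Let $\log^3n\le s<J$ and $r\le s/2$. Let $\Gamma_s$ and $\psi$ be independent of the layers below $s$, and define $\Gamma_t$ for $t<s$ by \eqref{rec}. W.o.p., if $\Gamma_t=\tilde\Gamma_t+\er$ for $r\le t\le s$, then
\[
\|\Gamma_rB_r\cdots\Gamma_{s-1}B_{s-1}\psi\|\le e^{-c\sqrt s}\|\psi\| .
\]
\end{lemma}

\begin{proof}
Put $\psi_s=\psi$, $\psi_t=\Gamma_tB_t\psi_{t+1}$ and $f_t=\psi_t^*(\Im\Gamma_t)^{-1}\psi_t$. With $X=\eta+B_t(\Im\Gamma_{t+1})B_t^T$ we have $\Im\Gamma_t=\Gamma_tX\Gamma_t^*$, so
\[
f_t=(B_t\psi_{t+1})^*X^{-1}B_t\psi_{t+1}\le f_{t+1}.
\]
By Lemma 1(c) and \eqref{one}, at all but $\log n$ levels $X\ge X'+2c$, where $X'=p^2\bar B_t(\Im\Gamma_{t+1})\bar B_t^T$. Also $\|X'\|\le C\sqrt s$ by Lemma 10(a). For positive matrices,
\[
(u+v)^*(X_1+X_2)^{-1}(u+v)\le u^*X_1^{-1}u+v^*X_2^{-1}v .
\]
Take $u=p\bar B_t\psi_{t+1}$, $v=B_t^\circ\psi_{t+1}$, $X_1=X'+c$ and $X_2=c$. At those levels we get
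\[
f_t\le(1-c/\sqrt s+C\delta_t^2)f_{t+1},\qquad\delta_t=\|B^\circ_t\psi_{t+1}\|/\|\psi_{t+1}\| .
\]
The vector $\psi_{t+1}$ is independent of layer $t$. So Lemma 11(a), applied layer by layer, gives $\E\exp(cn\sum\delta_t^2)\le e^{Cs^2}$. Hence $\sum\delta_t^2\le\log n$ w.o.p., and $f_r\le e^{-c\sqrt s+C\log n}f_s$.
\end{proof}

Call a complex symmetric matrix $V$ \emph{admissible} if it agrees with $-i\eta$ in the rows below level $J$, is independent of the layers below $J$, and satisfies $\|V\|\le1$ and $-\Im V\ge c\eta$. The matrix $-i\eta$ is an example.

\begin{lemma}
Let $V$ be admissible and $G=(H+V-E)^{-1}$. The following hold w.o.p.

(a) On the ball of radius two, $G=G^\loc+O(\eta^5)$, where $G^\loc$ depends only on $z$ and the layers below $J$.

(b) For $r\le J/4$, the restriction of $G$ to the ball of radius $r$ has norm at most $C(r+1)^C$. On $L_1$, $\Im G\ge c$. For $y\in L_1$, the block of $G$ on $\{x,y\}$ is $\diag(m_{d_x},m_{d_y})+\er$. Also $(QG)_{xx}=-d_x\gamma_1m_{d_x}+\er$.

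(c) $|G_{xy}|\le\exp(-\log^3n)$ for all $y$ at distance at least $s_0$ from $x$.
\end{lemma}

\begin{proof}
Delete the levels below $r$ from $H+V-E$, invert, and let $\Gamma_r$ be the block on $L_r$. By Schur's formula, \eqref{rec} holds for $r<J$. Condition on $\Gamma_J$. Its distance from $\bar\Gamma_J$ is at most $C\log(1/\eta)$.

Cut the levels from $J$ to $s=J/2$ into blocks of length $\lceil J^{3/5}\rceil$. In Cayley coordinates centred at $\Gamma^\loc$, a block is a holomorphic map $\varphi$ between unit balls with $\varphi(0)=0$. Let $Y$ be the unit direction of the incoming $\Gamma$. By Lemma 3 and Cauchy's estimate, $\|\varphi(tY)\|\le t/J+Ct^2$ for $0\le t\le1/2$. Thus there is a constant $c_1$ such that the point of this ray at any distance $d\le c_1$ is sent to distance at most $d/2$. A point of the ray at distance $d>c_1$ is then sent to distance at most $d-c_1/2$. There are more than $\log^{39}n$ blocks. So $\|\Gamma_s-\Gamma_s^\loc\|\le\eta^{10}$ with probability $1-O(e^{-n^c})$, uniformly in $\Gamma_J$.

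Let $\phi$ be the Hilbert--Schmidt distance from $\Gamma_s-\Gamma^\loc_s$ to the convex set $\{\|Y\|\le\eta^{10}\}$. We have just shown that $\E\phi\le1$. Both $\Gamma_s$ and $\Gamma_s^\loc$ are corners of resolvents $R$ of norm at most $C/\eta$. Changing an edge $a$ changes $R$ by $RT_aR$, where $T_a$ is supported on $a$ and $\|T_a\|\le C/\eta$. Let $Z$ be a subgradient of the distance, so that $\|Z\|_\HS\le1$. By convexity, the sum over $a$ of the squared decreases of $\phi$ is at most $Cn\eta^{-2}\max_R\|RZ^*R\|_\HS^2\le Cn\eta^{-6}$. A bound $v$ on this sum implies $\Pr(\phi>\E\phi+t)\le e^{-t^2/2v}$ \cite[Theorem 6.7]{BLM}. So w.o.p.
\[
\Gamma_s-\Gamma_s^\loc=Y_1+Y_2,\qquad\|Y_1\|\le\eta^{10},\quad\|Y_2\|_\HS\le\eta^{-4},
\]
with $Y_1,Y_2$ independent of the layers below $s$. For $r\le J/4$,
\[
\Gamma_r-\Gamma_r^\loc=(\Gamma^\loc_rB_r\cdots\Gamma^\loc_{s-1}B_{s-1})(Y_1+Y_2)(B_{s-1}^T\Gamma_{s-1}\cdots B_r^T\Gamma_r).
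\]
The outer factors have norm at most $C\sqrt J/\eta$, being resolvent blocks multiplied by $B_{s-1}$ or its transpose. Applying Lemma 4, along $\Gamma^\loc$, to each singular vector of $Y_2$, we get $\Gamma_r=\Gamma^\loc_r+O(\eta^7)$. This gives (a), and also $\Gamma_r=\tilde\Gamma_r+\er$.

Eliminating the levels above $r$ shows that $v^*(\Im G)v\ge c(r+1)^{-1}\|1_{L_r}Gv\|^2$ for $v$ supported in the ball of radius $r$. Taking $v$ on $L_r$ bounds the diagonal blocks of $G$, and taking $v$ on a lower level then bounds the others. The rest of (b) follows from Lemma 2 and
\[
G_{xx}=\Gamma_0,\qquad G_{L_1,x}=-\Gamma_1B_0^T\Gamma_0,\qquad G_{L_1L_1}=(\Gamma_1^{-1}+B_0^TB_0/z)^{-1}.
\]
For (c), let $t$ be the smaller of $J/4$ and the distance from $x$ to $y$. Then $G_{xy}=\pm\Gamma_0B_0\cdots\Gamma_{t-1}B_{t-1}\psi$, where $\psi$ is a column of the resolvent on the levels $\ge t$, restricted to $L_t$. We have $\|\psi\|\le C$ if $y\in L_t$, and $\|\psi\|\le C/\eta$ otherwise. Apply Lemma 4.
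\end{proof}

We now prepare the descent to small scales. For an edge $a$, let $\Delta_a$ be the $2\times2$ matrix by which $H$ changes when $\xi_a$ is flipped. Let $q_a\in\{p,1-p\}$ be the probability that resampling flips it. Note that $\sum_aq_a\Delta_a=-W$.

A \emph{state} consists of a configuration $H$, a set $U$ of edges called \emph{leads}, a weight $\theta>0$, and complex symmetric $2\times2$ matrices $g_a$, $a\in U$, with $\|g_a\|\le C$ and $w_a=\Im g_a\ge c$. It defines
\[
T_a=(\Delta_a^{-1}+g_a)^{-1}=\Delta_a+O(1/n),\qquad V=\theta\sum_{a\in U}q_aT_a,\qquad G=(H+V-E)^{-1}.
\]
We write $G_{ab}$ for $2\times2$ blocks and $|\cdot|$ for their Euclidean norm. The \emph{mismatch} of the state is $\mu=\max_a|G_{aa}-g_a|$. Put $\av f=\frac\theta n\sum_{a\in U}f_a$ and $\nu=\av1$. The matrix $\Lambda=-\Im V$ is the sum of the blocks $\Lambda_a=\theta q_aT_aw_aT_a^*=\theta q_aT_a^*w_aT_a\asymp\theta/n$. The Ward identity $\Im G=G\Lambda G^*=G^*\Lambda G$ gives, for real $v$,
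\begin{equation}\label{ward}
\av{|(Gv)_a|^2}\asymp v^T(\Im G)v,\qquad\|\Lambda^{1/2}G\Lambda^{1/2}\|\le1 .
\end{equation}

Put $Z_{ab}=(\theta q_b)^{1/2}w_a^{-1/2}G_{ab}T_bw_b^{1/2}$ and $\pi_a=w_a^{1/2}\Lambda_aw_a^{1/2}$. On families $u=(u_a)_{a\in U}$ of $2\times2$ matrices, with $\|u\|^2=\sum\Tr u_a^*\pi_au_a$, define
\[
(\cP u)_a=\sum_bZ_{ab}u_bZ_{ab}^*,\qquad(\cK u)_a=\sum_bZ_{ab}u_bZ_{ab}^T .
\]
By the Ward identity, $\sum_bZ_{ab}Z_{ab}^*=1$ and $\sum_aZ_{ab}^*\pi_aZ_{ab}=\pi_b$, up to relative errors $O(\mu)$. So, if $\Pi$ projects on the family $u_a\equiv1$, then
\begin{equation}\label{split}
\cP=\Pi+\Pi^\perp\cP\Pi^\perp+O(\mu).
\end{equation}
Put $\kappa=\max(\|\Pi^\perp\cP\Pi^\perp\|,\|\cK\|)$.

In the first state every edge is a lead and the weight is $\tau$. For $g_a$ we take the block on $a$ of $G^\loc$, centred at the even end of $a$, with $\eta=\tau$ and the least allowed $J$.

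\begin{lemma}
W.o.p.\ this state has negligible mismatch and $\kappa\le1-n^{-C}$. All entries of $G$ are $O(\log^Cn)$. For every centre $x$, Lemma 5(b) with $r\le2$ and Lemma 5(c) hold for $G$ up to negligible errors.
\end{lemma}

\begin{proof}
Fix $x$. Form $V^x$ from $V$ by dropping the leads within distance $2J+2$ of $x$ and adding $-i\tau$ on the ball $\mathcal B$ of radius $2J+4$. This matrix does not depend on the layers below $J$, and on $\cG$ it is admissible. Let $G^x$ be its Green function. Apply Lemma 5(b) to $(H-E-i\tau)^{-1}$, with $12J$ in place of $J$, and then Lemma 12. This gives $\|G^x_{\mathcal{BB}}\|\le n^C$ and $\|Ge_y\|^2\le C\Im G_{yy}/\tau\le n^C/\tau$ for all $y$. The difference $V-V^x$ is supported in $\mathcal B$ and has norm $O(\tau\sqrt n)$. So in the rows indexed by $\mathcal B$, the entries of $G-G^x=G^x(V^x-V)G$ are $O(\tau^{1/3})$. Lemma 5 for $G^x$ now gives everything except the bound on $\kappa$.

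The same argument applies to $V-i\tau^{11/10}$, with the same $G^\loc$. Subtracting the two Green functions and using the resolvent identity twice, we find
\begin{equation}\label{Gsq}
\tau(G^2)_{bb}=O(\tau^{1/10})\quad\text{for every edge }b .
\end{equation}

Let $\|u\|=1$. In the first case let $\Pi u=0$, $v=\cP u$ and $(Z',G')=(Z,G)$. In the second let $v=\cK u$ and $(Z',G')=(\bar Z,\bar G)$. Expanding the square gives
\[
\sum_{a,b}|\pi_a^{1/2}(Z_{ab}u_b-v_aZ'_{ab})|^2=1-\|v\|^2+O(\mu).
\]
Let $\delta=|1-\|v\|^2|+\tau^c$. It suffices to show $\|v\|^2\le n^C\delta$. Removing the local factors from $Z$, we have
\[
(\tau/n)^2\sum_{a,b}|G_{ab}\hat u_b-\hat v_aG'_{ab}|^2\le C\delta,\qquad\hat v_a=w_a^{1/2}v_aw_a^{-1/2},\quad|\hat u_b|\le C|u_b| .
\]
For a vertex $x$ consider the vectors $\Phi_x=(G_{xb}\hat u_b)_b$ and $\Psi_x=(G'_{xb})_b$, with norm $\av{|\cdot|^2}^{1/2}$. Write $\approx$ between two families, indexed by vertices together with boundedly many of their neighbours, if $\tau$ times the sum of the squared differences is at most $n^C\delta$. For neighbours $x,y$ we then have
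\[
\Phi_x\approx\alpha_{xy}\Psi_x+\beta_{xy}\Psi_y ,
\]
where $\alpha_{xy},\beta_{xy}$ are the entries of row $x$ of $\hat v_{\{x,y\}}$. From $(H-E)G=1-VG$ we get
\begin{equation}\label{eig}
\sum_yH_{xy}\Psi_y=E\Psi_x+O(\tau^{1/2}),\qquad\sum_yH_{xy}\Phi_y\approx E\Phi_x .
\end{equation}
By \eqref{ward} and the lower bound on $\Im G$, we have $\|\sum_{y\sim x}c_y\Psi_y\|^2\ge c\sum|c_y|^2$.

Subtract the expressions for $\Phi_x$ given by two neighbours $y,y'$, and eliminate $\Psi_x$ by \eqref{eig}. The coefficient of a third neighbour, joined to $x$ in $Q^n_p$, shows that $\alpha_{xy}\approx\alpha_{xy'}$. The coefficient of $y$ then shows that $\beta_{xy}\approx0$. So $\Phi_x\approx\alpha_x\Psi_x$ for some numbers $\alpha_x$. Now \eqref{eig} gives $\sum_yH_{xy}(\alpha_y-\alpha_x)\Psi_y\approx0$, whence $\alpha_x\approx\alpha_y$ along the edges of $Q^n_p$. By Lemma 1(d) and the Poincar\'e inequality on $Q^n$, $\alpha_x\approx\alpha$ for a constant $\alpha$. Thus $v_a\approx\alpha\cdot1$.

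In the first case $\Pi v=O(\mu)$, so $v\approx0$. In the second, multiply $\Phi_x\approx\alpha\Psi_x$ by $\tau G_{bx}$ and sum over $x$. By Cauchy--Schwarz, $\tau(G^2)_{bb}\hat u_b\approx\alpha\tau(GG^*)_{bb}$. Since $\tau(GG^*)_{bb}\ge c$, \eqref{Gsq} gives $\alpha\approx0$, and again $v\approx0$.
\end{proof}

Mark edges independently with probability $\tau^{1/10}$. Let $U_0$ be the set of marked edges with no other mark within distance $s_0$, and let $\rho_0=\Pr(a\in U_0)\sim\tau^{1/10}$. Keep only the leads in $U_0$, with weight $\theta=\tau/\rho_0$. This value of $\theta$ is fixed from now on. By Lemma 13(c), the conclusions of Lemma 6 persist.

Fix two vertices $x,x'$, and work on the event that no edge of $U_0$ is within distance $s_0+2$ of them. Let $\mathcal X$ be the union of the balls of radius two about them. The \emph{test vectors} are the vectors $e_y$ and $Qe_y$ that are supported in $\mathcal X$. The indices $i,j$ will run over test vectors and ends of leads. Put
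\[
\varepsilon=\max_{i,\ a\not\ni i}|G_{ia}|,\qquad b^2=\max_i\av{|G_{ia}|^41_{a\not\ni i}},\qquad k=\min(\nu,n^{1000}),\qquad\ell=k^{1/100}.
\]
Initially $\varepsilon,b\le n^C\exp(-\log^3n)$. We always keep $\nu\ge n^\alpha$ for a fixed small $\alpha>0$. Then $\log|U|=o(\ell)$.

A \emph{round} starts from a state with zero mismatch and has three steps.
\begin{enumerate}
\item For time $0\le s\le\theta/2$ the weight is $\theta-s$, and each lead has an independent clock of rate one. When the clock rings, the edge is resampled and ceases to be a lead.
\item Each remaining lead is kept with probability $1/2$, and the weight is doubled back to $\theta$.
\item The $g_a$ are adjusted so that the mismatch is zero.
\end{enumerate}
We also perform step 3 once before the first round; its effect is negligible.

\begin{lemma}
Suppose that $\Im G_{ii}\le C$ for all $i$. Put
\[
K=\frac\ell{1-\kappa},\quad\beta=b+\nu^{-1/2}+\ell\varepsilon^2+\tau^c,\quad\mu_*=CK\ell\beta,\quad\varepsilon'=\varepsilon+\mu_*,
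\]
and suppose $K^3\varepsilon'=o(1)$. Outside an event of probability $e^{-\sqrt\ell}+O(N^{-D})$ the round can be carried out, every $G_{ij}$ changes by at most $\mu_*$, and the new values of $b$ and $\kappa$ satisfy
\[
b'\le2^{-1/2}e^{C\kappa}b+C(\nu^{-1/2}+\ell\varepsilon'^2+\tau^c),\qquad\kappa'\le\frac\kappa{2-\kappa}+C\ell\varepsilon' .
\]
\end{lemma}

\begin{proof}
In step 1 we form $\av\cdot$, $Z$, $\cP$ and $\cK$ from the current $G$ and the current leads, but with the weight $\theta$. When $e$ rings, $G$ jumps by $-G_{\cdot e}\mathcal T_eG_{e\cdot}$. Here $\mathcal T_e=(\Delta_e^{-1}+G_{ee})^{-1}+O(\theta)$ if the edge flips, and $\mathcal T_e=O(\theta)$ otherwise. Between rings, $dG/ds=\sum_eq_eG_{\cdot e}T_eG_{e\cdot}$. These contributions cancel in the mean up to the mismatch. The drift of $G$ is
\begin{equation}\label{drift}
GXG,\qquad X\text{ block diagonal on the leads},\quad\|X\|\le C(\mu+n\theta)/n .
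\end{equation}
By \eqref{ward}, in time $\theta$ such a drift changes each entry, and each row in the norm $\av{|\cdot|^2}^{1/2}$, by $O(\mu+n\theta)$. By the Schur test it changes $\cP$ and $\cK$ by the same order.

Quantities carrying the index of a lead $a$ are frozen just before $a$ rings. The term $e=a$ is then uncompensated. It only multiplies the rows and columns of $a$ by $1+O(\theta)$, and we ignore it.

We use Freedman's inequality \cite{Tr}: a martingale of $d\times d$ matrices with jumps at most $R$ and predictable variations at most $v^2$ stays below $\ell(v+R)$, except with probability $2de^{-c\ell}$. Stop the process when one of the bounds $\varepsilon(s)\le\varepsilon'$, $b(s)\le C\beta$, $|G_{ij}(s)-G_{ij}(0)|\le C\ell\beta$ fails. The estimates below show that, with suitable constants, this does not happen.

\emph{Entries.} The jumps of $G_{ij}$ are $O(\varepsilon'^2)=O(\beta)$. Its variation is at most $C\sup_s\av{|G_{ie}|^2|G_{ej}|^2}\le C\beta^2$. By \eqref{drift} and Gronwall's inequality, all entries move by $O(\ell\beta)$. In particular $\mu\le C\ell\beta$.

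\emph{The operators.} The part of the jump of $\cP$ that is linear in $\mathcal T_e$ is a bounded sum of terms $n^{-1/2}D_eSD_e'$. Here $S$ is a component of $\frac\theta nG_{UU}$ or of its conjugate, so $\|S\|\le C$ by \eqref{ward}. The matrices $D_e,D_e'$ are block diagonal with blocks $O(|G_{ae}|)$, $a\ne e$. These jumps are $O(\varepsilon'^2)$, and their variations are at most $C\varepsilon'^2\max_a\av{|G_{a\cdot}|^2}\le C\varepsilon'^2$. The quadratic part is the product of the $e$th column and the $e$th row of $\cP$, divided by $\theta q_e$, up to a relative error $O(\mu+n\theta)$. It has jumps and variations $O(\beta^2)$, and its mean rate is $\theta^{-1}(\cP^2+O(\ell\beta))$. So, on the leads present at time $s$,
\[
\cP(s)=\cP(0)+\theta^{-1}\int_0^s\cP(s')^2ds'+O(\ell\varepsilon'),
\]
and likewise for $\cK$. Now \eqref{split} holds for $(1-s'/\theta)\cP(s')$. Restricted to the leads present at time $s$, every $\Pi(s')$ is a multiple of $\Pi(s)$. Hence $\kappa(s)\le\kappa+\theta^{-1}\int_0^s\kappa(s')^2ds'+C\ell\varepsilon'$, and so $\kappa(s)\le\kappa/(1-\kappa/2)+C\ell\varepsilon'$.

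\emph{Fourth powers.} Fix $i$ and put $r_a=|G_{ia}|^21_{a\not\ni i}$. The linear part of the jump of $\av{r^2}$ is at most $Cn^{-1/2}|G_{ie}||f_e|$, where $f_e=\frac\theta n\sum_{a\neq e}G_{ea}\overline{G_{ai}}r_a$. By \eqref{ward}, both $\max|f|^2$ and $\av{|f|^2}$ are at most $C\av{r^3}\le C\varepsilon'^2\av{r^2}$. So this part contributes a martingale of size $C\ell\varepsilon'^2\beta$. The rest of the jump is at most
\[
\frac Cn\,r_e\cdot\frac\theta n\sum_{a\ne e}|G_{ea}|^2\big(r_a+r_e|G_{ea}|^2\big)\le C\varepsilon'^2\beta^2 .
\]
By positivity, $\frac\theta n\sum_a|G_{ea}|^2r_a\le C\Tr(\cP(r\cdot1))_e$. So by \eqref{split} and $\av r\le C$, the mean rate of the rest is at most $C\theta^{-1}\big((\kappa+\ell\varepsilon')\av{r^2}+1/\nu\big)$. Its fluctuation is $O(\ell\varepsilon'\beta^2)$. The drift \eqref{drift} contributes $O(\varepsilon'\ell\beta^2)$. Gronwall's inequality gives
\[
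b(s)^2\le e^{C\kappa}b^2+C/\nu+C\ell\varepsilon'^2\beta,\quad\text{so}\quad b(s)\le e^{C\kappa}b+C(\nu^{-1/2}+\ell\varepsilon'^2+\tau^c).
\]
This is $O(\beta)$ because $K^3\varepsilon'=o(1)$.

At the end of step 1 the true weight is $\theta/2$. This divides $\kappa(s)$ by $2$ and $b(s)$ by $\sqrt2$. Step 2 is covered by Lemma 13(c).

\emph{Step 3.} Replace $g_a$ by $g_a+w_a^{1/2}u_aw_a^{1/2}$, with $u_a$ symmetric. Let $\varphi(u)_a=w_a^{-1/2}(G_{aa}(u)-g_a)w_a^{-1/2}$. We must solve $u=\varphi(u)$. Use the norm $\|u\|_\infty=\max\|u_a\|$. By Lemma 12, $\varphi$ is holomorphic and bounded on a ball of constant radius. Also $\varphi(0)=O(\ell\beta)$ and $\varphi'(0)=\cK$. We have
\[
\|\cK^t\|_{\infty\to\infty}\le\min\big((1+C\mu)^t,\ C|U|^{1/2}\|\cK\|^t\big),
\]
so $\|(1-\cK)^{-1}\|_{\infty\to\infty}\le CK$. Since $K^2\ell\beta=o(1)$, the map $u\mapsto(1-\cK)^{-1}(\varphi(u)-\cK u)$ is a contraction of a ball of radius $CK\ell\beta$. Moving $V$ linearly to its new value is a drift of the form \eqref{drift}, run for time $\theta$, with $\mu_*$ in place of $\mu$. It changes the entries and $\kappa$ by $O(\mu_*)$, and $b$ by $O(\varepsilon'\mu_*)$.
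\end{proof}

We iterate Lemma 7. At first $K\le n^C$, and each round multiplies $\varepsilon+b+\tau^c$ by at most $n^C$. The map $\kappa\mapsto\kappa/(2-\kappa)$ doubles $(1-\kappa)/\kappa$. So after $O(\log n)$ rounds, $\varepsilon$, $b$ and $\kappa$ are all below $n^{-1000}$. From then on, induction gives
\begin{equation}\label{inv}
b\le k^{-0.49},\quad\varepsilon\le k^{-0.45},\quad\kappa\le k^{-0.4},\quad\mu_*\le Ck^{-0.47}.
\end{equation}
Indeed, there are at most $n$ rounds with $k=n^{1000}$, and afterwards $k$ decreases geometrically. So the total change of any $G_{ij}$ or $g_a$ is at most $k^{-0.46}$. The probability of a failure up to a given round is at most $e^{-k^c}+O(N^{-D})$.

The precision $k^{-0.46}$ deteriorates as $k$ decreases. For certain differences we need a precision that does not. Let $S_x=n^{-1}\sum_{y\sim x}e_ye_y^T$. Define real numbers $c_1,c_2$ by $-p\gamma_1m=c_1m+c_2$. Consider the two pairs
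\begin{equation}\label{obs}
(D,c_D)=(S_x-S_{x'},\,0),\qquad(D,c_D)=\big(\tfrac12(S_xQ+QS_x)-c_1S_{x'},\,c_2\big).
\end{equation}

\begin{lemma}
Let $x,x'$ be at distance at least $s_0+4$, and let $\cA=\Im G$. After any round with $n^\alpha\le\nu\le n$, on the event that no failure has occurred,
\[
\E\big(|\Tr DG-c_D|^2+\Tr\cA D\cA D\big)\le n^{-1/3}.
\]
\end{lemma}

\begin{proof}
Put $Y=GDG^*$, $Y'=GDG$, $\phi=\Tr DG-c_D$ and
\[
f^2=\Tr\cA D\cA D=\|\Lambda^{1/2}Y\Lambda^{1/2}\|_\HS^2=\|\Lambda^{1/2}Y'\Lambda^{1/2}\|_\HS^2,\qquad y^2=\av{|Y_{aa}|^2+|Y'_{aa}|^2}.
\]
Start at the last round with $\nu\ge n^{1000}$. The entries on $\mathcal X$ are still within $n^{-460}$ of their initial values. So Lemmas 1(c) and 6 give $\phi=\er$ and $f\le C\|D\|_\HS\le Cn^{-1/2}$. Also $y\le Cnb\le n^{-400}$.

From here on let $f,y,\phi$ denote $L^2$ norms, for the process killed at a failure. We estimate their increments in a round, with suprema over the round on the right sides. Step 2 has negligible effect, because the thinning is unbiased. Step 3 is a drift of the form \eqref{drift}.

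Over a round, such a drift changes $\cA$ by $\cA^{1/2}O(\mu_*)\cA^{1/2}$. The quadratic part of a jump of $f^2$ is $O(|Y_{ee}|^2+|Y'_{ee}|^2)/n$. So $f^2$ increases by at most $C\mu_*f^2+Cy^2$.

A jump of $\phi$ equals $-\Tr\mathcal T_eY'_{ee}$, and its drift is $\Tr XY'$. So $\phi$ increases by at most $C(1+\mu_*\sqrt\nu)y$.

The linear part of a jump of $Y_{aa}$ is $O(n^{-1/2}|G_{ae}||Y_{ea}|)$, and contributes $C\varepsilon f$ to $y$. The drift contributes $C\mu_*f$, by Cauchy--Schwarz and \eqref{ward}. The quadratic part is $G_{ae}\mathcal T_eY_{ee}\mathcal T_e^*G_{ae}^*$. Its fluctuation contributes $Cby$. Its mean is given by $\cP$ applied to the family $w_a^{-1/2}Y_{aa}w_a^{-1/2}$. The $\Pi$-component of this family has norm at most $C\nu^{-1/2}|\Tr\Lambda Y|$, and $\Tr\Lambda Y=\Tr D\cA=\Im\phi$. For $Y'$ the same holds with $\cK$, and there is no $\Pi$-component. So $y$ increases by at most $Ck^{-0.4}y+Ck^{-0.45}(f+\phi)$.

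Summing over the rounds, $y\le Ck^{-0.45}\sup(f+\phi)+Cn^{-400}$. The total increments of $f$ and $\phi$ are therefore $o(1)\sup(f+\phi)+O(1/n)$. Hence $f+\phi=\er$.
\end{proof}

From now on $G(z)=(H-z)^{-1}$. Call $z$ \emph{microscopic} if $N(z-E)$ stays in a fixed compact subset of $\mathbb C\setminus\mathbb R$. Write $X\prec1$ if $\E|X|^q1_\Omega=O(n^\epsilon)$ for all $q,\epsilon>0$, and $X\prec Y$ if $X/Y\prec1$.

\begin{lemma}
(a) Let $v,v'$ be test vectors, $n^\alpha/N\le\eta\le n^{-2}$ and $k=\min(N\eta,n^{1000})$. On $\Omega$, $|v^TG(E+i\eta)v'|\le\log^Cn$ outside an event of probability $e^{-k^c}+O(N^{-D})$. Moreover $v^TG(z)v'\prec1$, both for these $z=E+i\eta$ and for microscopic $z$.

(b) For microscopic $z,z'$ and $x,x'$ as in Lemma 8, the quantities $\Tr DG(z)-c_D$ and $\big(G(z)(S_x-S_{x'})G(z')\big)_{xx}$ are $O(n^{-c})$ in $L^2(\Omega)$.
\end{lemma}

\begin{proof}
For $\eta\ge\tau^2$ use Lemma 5. For smaller $\eta$ we realize $H$ as the configuration after round $j$. The marks, clocks and thinnings do not look at the edge variables. So this configuration has the law of $Q^n_p$ and is independent of $U_0$ and of the current set of leads $U_j$. Its degrees differ from the initial ones by at most one, which is harmless because $c_0$ is arbitrary. The event that $U_0$ stays away from $x,x'$ has probability at least $1/2$. By independence, restricting to it costs a factor $2$.

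Let $G^\circ$ be the Green function of the state, and $\cA=\Im G^\circ$. Let $\rho_j=\Pr(a\in U_j)$ and $\eta_j=\theta\rho_j$. Then $\eta_{j+1}\sim\eta_j/2$, and $\nu\asymp N\eta_j$ w.o.p. With $1_a$ the identity on the ends of $a$, put
\[
G_1=\big(H-E-\eta_j(W+i)\big)^{-1},\qquad G_2=\Big(H-E+\theta\sum_{a\in U_j}(q_a\Delta_a-i1_a/n)\Big)^{-1}.
\]
Lemma 12 compares $G^\circ$ with $G_2$, with $K=O(1)$, once the common real term is absorbed in $H$. It also compares $G_1$ with $G(E+i\eta_j)$, with $K=O(\log n)$. Given $H$, the potential in $G_1$ is the mean of the potential in $G_2$. Suppose that
\begin{equation}\label{apr}
\Im G_{yy}(E+i\eta)\le n^{1002}\quad\text{for all $y$ and all }\eta\ge\eta_j .
\end{equation}
Put $R=|G(E+i\eta_j)|$. Then $R\le C\sum_{0\le t\le2n}\Im G(E+i2^t\eta_j)$, so $R_{yy}\le n^C$. Lemma 13(b) with this $R$ shows that $G_1-G_2$ is negligible on $\mathcal X$. Altogether, on $\mathcal X$ and up to negligible errors,
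\begin{equation}\label{trans}
G(E+i\e{}ta_j)=G^\circ+\cA^{1/2}O(\log^Cn)\cA^{1/2},
\end{equation}
and $\Im G(E+i\eta_j)$ and $\cA$ bound each other up to a factor $\log^Cn$. This proves the first claim of (a) at $\eta_j$. By Lemma 12 it holds at nearby $\eta$ as well.

It remains to verify \eqref{apr}. Recall that $\eta\Im G_{yy}(E+i\eta)$ is increasing in $\eta$. As long as $N\eta_j\ge n^{1000}$, the bound just proved holds w.o.p. Together with a union bound over $x$, it gives \eqref{apr} at $\eta_{j+1}$. The failure probabilities add up over the at most $n$ rounds. The last such round gives \eqref{apr} for all $\eta\ge1/N$.

Now let $z$ be microscopic, or $z=E+i\eta$ with $1/N\le\eta\le n^{-2}$. For every $k\in[n^\alpha,n^{1000}]$, Lemma 12 and the first claim give $|v^TG(z)v'|\le k^C$, outside an event of probability $e^{-k^c}+O(N^{-D})$. Also $\|G(z)\|\le CN$, and $\alpha$ is arbitrary. So $v^TG(z)v'\prec1$.

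For (b), take a round with $k\asymp N\eta_j\asymp n^\alpha$. By (a) and H\"older's inequality we may ignore its failure. By \eqref{trans} and Lemma 12, on $\mathcal X$ and up to negligible errors,
\[
G(z)=G^\circ+R_z,\qquad R_z=\cA^{1/2}O(k^C)\cA^{1/2}.
\]
Put $f=\|\cA^{1/2}D\cA^{1/2}\|_\HS$. By Lemma 8, $f$ is $O(n^{-1/6})$ in $L^2$.

We first bound the trace norm. Let $\cA'=\Im G(E+i\eta_j)$ and $M=n^{1/10}$. Let $P$ be the spectral projection of $H$ on $|\lambda-E|\le M\eta_j$. By (a), $\operatorname{rank}P\prec Mk$. Also $(1-P)\cA'\le\frac2M\Im G(E+iM\eta_j)$. The matrix $D$ is a combination of rank-one matrices built from test vectors, with coefficients of bounded total size. Splitting $\cA'^{1/2}D\cA'^{1/2}$ into blocks according to $P$, we obtain
\[
\|\cA^{1/2}D\cA^{1/2}\|_1\le X\big(\sqrt{Mk}\,f+1/M\big),\qquad X\prec1 .
\]
For small $\alpha$, this shows that $\Tr DR_z$ is $O(n^{-c})$ in $L^2$. Lemma 8 handles $\Tr DG^\circ-c_D$.

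Finally let $D=S_x-S_{x'}$. The term $(R_zDR_{z'})_{xx}$ is $O(k^Cf)$. By Lemma 6 and \eqref{inv}, the mean square of $G^\circ_{xy}$ over the neighbours $y$ of $x$, or of $x'$, is $O(k^{-0.9})$. By (a), the entries of $R_z$ are $\prec1$. So the three terms containing $G^\circ$ are $\prec k^{-0.45}$.
\end{proof}

We can now prove the Theorem. For (ii), let $\eta=n^{1000}/N$ and apply Lemma 9(a) to all vertices and to a grid of energies of mesh $\eta$. An eigenvector whose eigenvalue is within $\eta$ of $E$ satisfies $|u(x)|^2\le2\eta\Im G_{xx}(E+i\eta)$. This proves (ii).

For (i), put $g(z)=N^{-1}\Tr G(z)$, $z_j=E+w_j/(N\Im m)$ and $G_j=G(z_j)$. The function
\[
\s(w)=\frac{g(E+w/(N\Im m))-\Re m}{\Im m}
\]
has the form required in Remark 2, with $x_j=\pi\varrho(E)N(\lambda_j-E)$. Let $\Phi=\prod_{j\ge2}\s(w_j)$. Average Lemma 9(b) over $x'$. The average of $S_{x'}$ is $1/N$, and the $x'$ close to $x$ form a negligible fraction. So, up to $O(n^{-c})$ in $L^2(\Omega)$,
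\begin{equation}\label{que}
\Tr S_xG_1=g(z_1),\qquad N^{-1}\Tr QG_1=c_1g(z_1)+c_2,\qquad(G_1S_xG_j)_{xx}=N^{-1}(G_1G_j)_{xx}.
\end{equation}
The second relation also uses an average over $x$. By Cauchy's formula, the third may be differentiated in $w_j$.

We start from the identity
\[
1+z_1g(z_1)=\frac pN\Tr QG_1+\frac2{N\sqrt n}\sum_{a=\{x,y\}}(\xi_a-p)(G_1)_{xy}.
\]
Multiply it by $\Phi1_\Omega$ and use $\E(\xi_a-p)F=\sigma^2\E\,\partial_aF$, where $\partial_aF=F|_{\xi_a=1}-F|_{\xi_a=0}$. The difference $\partial_a1_\Omega$ vanishes outside an event of probability $e^{-cn}$. So by Lemma 9(a), applied with a smaller $c_0$, it contributes $o(1)$. The same lemma and the Ward identity show that the entries of $G_j$ and $G_j^2/N$ are $\prec1$. Up to errors $\prec1/n$, the resolvent identity then gives
\[
\partial_a(G_1)_{xy}=-\frac{(G_1)_{xx}(G_1)_{yy}+(G_1)_{xy}^2}{\sqrt n},\qquad\partial_ag(z_j)=-\frac{2(G_j^2)_{xy}}{N\sqrt n}.
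\]
These errors contribute $o(1)$. Summing over $a$ and using \eqref{que}, we get
\[
\E1_\Omega\Big[\Big(P(g(z_1))+\frac{\sigma^2\Tr G_1^2}{N^2}\Big)\Phi+\frac{2\sigma^2}{\Im m}\sum_{j\ge2}\frac{\Tr G_1G_j^2}{N^3}\prod_{i\ne1,j}\s(w_i)\Big]\to0 ,
\]
where $P(g)=\sigma^2g^2+(E-pc_1)g+1-pc_2$. This polynomial is real. By \eqref{gam}, $P(m)=1+\zeta m+p^2\gamma_1m=0$. Hence $P(g(z_1))=\sigma^2(\Im m)^2(\s(w_1)^2+1)$. Moreover,
\[
\frac{\Tr G_1^2}{N^2}=(\Im m)^2\s'(w_1),\qquad\frac{\Tr G_1G_j^2}{N^3}=(\Im m)^3\,\partial_{w_j}\frac{\s(w_1)-\s(w_j)}{w_1-w_j}.
\]
Dividing by $\sigma^2(\Im m)^2$ gives \eqref{loop}, and (i) follows. \qed

\section{Auxiliary Results}

Let $\mathbf J$ be the Jacobi operator on $\ell^2(\{0,1,\dots\})$ with zero diagonal and $\mathbf J_{j,j+1}=p\sqrt{j+1}$. Its spectral measure at $0$ is Gaussian with variance $p^2$. Let $\gamma_j$ be the $(j,j)$ entry of the resolvent at $\zeta$ of its restriction to $\{j,j+1,\dots\}$. Then
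\begin{equation}\label{gam}
\gamma_0=m,\qquad\Im\gamma_j>0,\qquad-\gamma_j^{-1}=\zeta+p^2(j+1)\gamma_{j+1}.
\end{equation}
Put $a_j=m\prod_{i=1}^jp\sqrt i\,\gamma_i$ and $\omega_j=\sigma^2a_{j-1}^2$.

\begin{lemma}
(a) $|\gamma_j|\le C(j+1)^{-1/2}$ and $\Im\gamma_j\ge c/(j+1)$.

(b) $\prod_{i=j+1}^{j+t}p\sqrt i\,|\gamma_i|\le C(j+t+1)^C\exp(-ct/\sqrt{j+t+1})$.

(c) For $E\ne0$, the coefficients of $(1-\sum_{j\ge1}\omega_js^j)^{-1}=\sum_{j\ge0}u_js^j$ satisfy $u_j=O(j^{-D})$ for every $D$.
\end{lemma}

\begin{proof}
Let $f$ be the $j$th column of the restricted resolvent, so that $f_j=\gamma_j$ and $\Im\gamma_j=\|f\|^2\Im\zeta$. The transfer matrix from $(f_{i-1},f_i)$ to $(f_i,f_{i+1})$ is a rotation plus $O(i^{-1/2})$. So $\|f\|^2\ge c\sqrt j|\gamma_j|^2$, which gives the upper bound in (a). By \eqref{gam}, $|\gamma_j|\ge c(j+1)^{-1/2}$ and
\[
\Im\gamma_j=|\gamma_j|^2\big(\Im\zeta+p^2(j+1)\Im\gamma_{j+1}\big).
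\]
This gives the lower bound. It also shows that $p^2(j+1)|\gamma_j|^2\Im\gamma_{j+1}/\Im\gamma_j\le1-c(j+1)^{-1/2}$. Multiplying these inequalities gives (b).

By (b), $\omega(s)=\sum\omega_js^j$ is smooth on the closed unit disc. So for (c) it suffices to show that $\omega(s)\ne1$ there. The numbers $\pm a_j$ form a column of $(\mathbf J-\zeta)^{-1}$, so $\sum|\omega_j|=\sigma^2\Im m/\Im\zeta=1$. If $\omega(s)=1$, then all $\omega_js^j$ are positive. Then all $\gamma_j^2s$ are positive, so all $\gamma_j$ have the same argument $\vartheta$. The real part of \eqref{gam} reads
\[
\cos\vartheta\,\big(|\gamma_j|^{-1}+p^2(j+1)|\gamma_{j+1}|\big)=-\Re\zeta .
\]
Letting $j\to\infty$ gives $\cos\vartheta=0$. Hence $\Re\zeta=\Re m=0$, and $E=0$.
\end{proof}

\begin{lemma}
Let $t<J$, and let $v,Z,Y$ be deterministic.

(a) $\Pr\big(\|B_t^\circ v\|>(C\sqrt{(t+1)/n}+\delta)\|v\|\big)\le2e^{-cn\delta^2}$.

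(b) With probability $1-O(e^{-n^c})$, $\|B^\circ_tZ\|\le n^{1/10}\max_y\|e_y^TZ\|+n^{-1/4}\|Z\|$.

(c) With the same probability, $B^\circ_tY(B_t^\circ)^T=\diag\big(\frac{\sigma^2}n\sum_{y\in L_{t+1},\,y\sim w}Y_{yy}\big)_w+\er\|Y\|$.
\end{lemma}

\begin{proof}
In (a), the norm is a convex function of the edge variables, with Lipschitz constant $\|v\|/\sqrt n$ and mean square at most $(t+1)\|v\|^2/n$. Apply Talagrand's inequality \cite[Theorem 6.10]{BLM}.

In (b), $B^\circ_tZ$ is a sum of independent matrices of norm at most $\|Z\|/\sqrt n$. Its two variances are at most $\max_y\|e_y^TZ\|^2$ and $(t+1)\|Z\|^2/n$. Apply the matrix Bernstein inequality \cite{Tr}.

In (c), the terms in which one edge occurs twice give the diagonal matrix, by Hoeffding's inequality. For the others, decoupling \cite{dM} allows us to replace the second factor by an independent copy $B'$. By (a), the rows of $YB'^T$ have norm at most $n^{-1/3}\|Y\|$. Now apply (b).
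\end{proof}

\begin{lemma}
Let $H'$ be real symmetric and $P$ a coordinate projection. Let $V,V'$ be complex symmetric and supported on $P$, with $-\Im V\ge\lambda P$, $-\Im V'\ge\lambda P$ and $\|V\|,\|V'\|\le K\lambda$. If $G=(H'+V)^{-1}$ exists, so does $G'=(H'+V')^{-1}$, and
\[
\Im G'\le CK^3\Im G,\qquad G'=G+(\Im G)^{1/2}O(K^2)(\Im G)^{1/2}.
\]
The same relations hold for the restrictions of $G,G'$ to any set of vertices.
\end{lemma}

\begin{proof}
A null vector of $H'+V'$ vanishes on $P$, so it is a null vector of $H'+V$. Put $X=V-V'$. We have $\|PG'P\|\le1/\lambda$ and $\lambda GPG^*\le\Im G$. The claims follow from $G'=G+G(X+XG'X)G$, from $PG'=(1+PG'X)PG$, and from $\Im G'\le K\lambda G'^*PG'$.
\end{proof}

\begin{lemma}
Let $x_a\in\{0,1/\rho\}$ be random weights of mean one that split into $\tau^{-o(1)}$ classes, each consisting of independent variables. All other data are deterministic, and all dimensions are at most $N^C$. The following hold w.o.p.

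(a) Suppose that $\|\sum b_ab_a^*\|$ and $\|\sum b_a'b_a'^*\|$ are at most $n^C$, and that $\|b_a\|^2,\|b'_a\|^2\le n^C\rho\tau^{2/5}$. Then $\|\sum(x_a-1)b_ab_a'^*\|\le\tau^{1/6}$.

(b) Let $V_a$ be $2\times2$ blocks on edges inside a vertex set $\mathcal S$, and let $G$ be symmetric and invertible. Suppose that, for a real matrix $R\ge0$ on $\mathcal S$,
\[
G_{\mathcal{SS}}=R^{1/2}O(n^C)R^{1/2},\qquad(Gv)_{\mathcal S}=R^{1/2}O(n^C),\qquad(Gv')_{\mathcal S}=R^{1/2}O(n^C).
\]
Suppose also that $\|R\|\,\big\|\sum\|V_a\|1_a\big\|\le n^C$ and $\|V_a\|\|R_{aa}\|\le n^C\rho\tau^{2/5}$. Then $G'=(G^{-1}+\sum(x_a-1)V_a)^{-1}$ exists, $v^T(G'-G)v'=O(\tau^{1/7})$, and $((G'-G)v)_{\mathcal S}=R^{1/2}O(\tau^{1/7})$.

(c) Take a state with weight $\theta'$, with $\nu\ge1$, and with entries $G_{ij}=O(n^C)$. Keep the leads with $x_a\ne0$, with weight $\theta'/\rho$, where $(\theta',\rho)$ is $(\tau,\rho_0)$ or $(\theta/2,1/2)$. Then the entries $G_{ij}$ change negligibly, and $\kappa$ increases by at most $O(\mu)$ plus a negligible amount. In the second case $b$ also increases negligibly.
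\end{lemma}

\begin{proof}
Part (a) is the matrix Bernstein inequality, applied in each class. The weights used in Section 2 qualify. They are either independent, or independent at distances above $2s_0+2$, and a ball of that radius has $\tau^{-o(1)}$ edges.

For (b), let $X=\sum(x_a-1)V_a$. Part (a) gives $\|R^{1/2}XR^{1/2}\|\le\tau^{1/6}$. Expand $G'$ in a Neumann series.

For (c), let $\mathcal S$ consist of the ends of the leads. Put $S=G_{\mathcal{SS}}$, $R_0=(S^*S)^{1/2}+(SS^*)^{1/2}$, and
\[
R=R_0+\Re\big(G_{\mathcal Si}G_{\mathcal Si}^*+G_{\mathcal Sj}G_{\mathcal Sj}^*\big).
\]
The polar decomposition gives the factorizations required in (b). A diagonal entry of $R_0$ is at most twice the norm of a row of $S$. So \eqref{ward} gives $\|R\|\le n^C/\theta'$ and $\|R_{aa}\|\le n^C\theta'^{-1/2}$, and (b) applies. The entries therefore change by $O(\tau^{1/7})$. The rows change by $O(n^C\rho^{-1/2}\tau^{1/7})$ in the new norm $\av{|\cdot|^2}^{1/2}$. Both amounts are negligible. By the Schur test, we may compute the new $\cP$, $\cK$ and $b$ with the old $G$. The claim on $b$ then follows from (a) for scalars.

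In orthonormal coordinates the new operators are $\mathbf x^{1/2}\cP\mathbf x^{1/2}$ and $\mathbf x^{1/2}\cK\mathbf x^{1/2}$, where $\mathbf x=\diag(x_a)$. The range of $\mathbf x^{1/2}\Pi\mathbf x^{1/2}$ is that of the new $\Pi$. Let $M$ be $\cP-\Pi$ or $\cK$, so that $\|M\|\le\kappa+O(\mu)$. Write $|M|=(M^*M)^{1/2}$. By the polar decomposition,
\[
\|\mathbf x^{1/2}M\mathbf x^{1/2}\|^2\le\big\||M|^{1/2}\mathbf x|M|^{1/2}\big\|\ \big\||M^*|^{1/2}\mathbf x|M^*|^{1/2}\big\| .
\]
The rows and columns of $M$ have norm at most $n^C\theta'^{1/2}$, so the diagonal entries of $|M|$ and $|M^*|$ obey the same bound. By (a), each factor on the right is at most $\|M\|+\tau^{1/6}$.
\end{proof}

\section{Concluding Remarks}

The hypothesis $p>1/2$ entered only through the lower bound on the degrees. We expect the Theorem to hold for all fixed $p$. For $p\le1/2$ there are vertices of very small degree, where $\Im G$ degenerates, and we have not treated them. For $p\to0$, and in particular in the sparse regime of \cite{So}, the bulk statistics remain open.

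At $E=0$ one expects the statistics of the chiral Gaussian Orthogonal Ensemble. We used $E\ne0$ in Lemmas 5, 6 and 10(c), so new ideas are needed there. Finally, we made no attempt to optimize the power of $\log N$ in part (ii), which should be one.

\end{document}
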